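\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem*{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\Int}{Int}

\title{Positive pairs of tight contact structures and foliations without Reeb components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a closed oriented three-manifold carries a positive pair of tight contact structures if and only if it carries a cooriented foliation without Reeb components. This removes the integrability hypothesis from a theorem of Colin and Firmo and proves a conjecture of Massoni. In particular, such a manifold is irreducible or is $S^1\times S^2$. The main tool is a uniqueness theorem for the integral surfaces of the plane field attached to the pair.

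\smallskip\noindent
\textit{Keywords}: contact structure, positive pair, tight, foliation, Reeb component.

\noindent
\textit{AMS codes}: 57K33, 57R30, 37D30.
\end{abstract}

\section{Introduction}

A positive and a negative contact structure on an oriented three-manifold form a \emph{positive pair} if some vector field is positively transverse to both. Such pairs arise by perturbing foliations \cite{ET}, and they can be chosen tight when the foliation has no Reeb component \cite{Co2,Bo}. Colin and Firmo \cite{CF} began the study of the converse. Extending a construction of Mitsumatsu \cite{Mi} and Eliashberg--Thurston, they attach to a normalized pair a continuous plane field $\lambda$. They prove that if both structures are tight and $\lambda$ is uniquely integrable, then the manifold carries a foliation without Reeb components.

Unique integrability fails in general. Massoni \cite{Ma} showed that $\lambda$ is nevertheless tangent to a branching foliation as soon as one of the structures is tight. He obtained a taut foliation when every point lies on a loop positively transverse to both structures, and he conjectured that tightness of the two structures suffices to give a foliation without Reeb components \cite[Conjecture~1]{Ma}. The question reappears in \cite[\S 2.3]{NY}, together with the weaker question, already raised in \cite{CF}, of whether the manifold must be irreducible.

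We prove the conjecture, with no additional hypothesis: a closed oriented three-manifold carries a positive pair of tight contact structures exactly when it carries a cooriented foliation without Reeb components (Theorem~\ref{t:main}). It is then irreducible with universal cover $\R^3$, unless it is $S^1\times S^2$.

We first deform the pair so as to flatten the saddle singularities of the vector field directing $\xi_+\cap\xi_-$ (Proposition~\ref{p:reduce}). The plane field $\lambda$ then becomes uniquely integrable in the basin of any attracting closed orbit, off the orbit itself (Theorem~\ref{t:unique}). This lets us enclose the obstructions to tautness in a Seifert fibred submanifold. Tightness controls $\lambda$ on the boundary of its solid torus components, and we refoliate these components.

Besides the theorem of Massoni, on which the proof depends, we use several known ideas. The comparison of self-linking numbers comes from \cite{CF}. The transport of the contact condition along leafwise arcs, in Lemma~\ref{l:solid}, is adapted from \cite{ET}. The proof of Theorem~\ref{t:unique} is in the spirit of the work of Pujals and Sambarino on dominated splittings \cite{PS}. Lemma~\ref{l:fill} is a variant of filling constructions of Gabai \cite{Ga2}, Li \cite{Li} and Delman--Roberts \cite{DR}.

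\section{Pairs of contact structures}

\subsection{Contact structures and foliations}

Throughout, $V$ is a closed connected oriented three-manifold. Plane fields and foliations are cooriented. Foliations are topological. Each is isotopic to a \emph{$C^0$ foliation}, that is, one with $C^1$ leaves and a continuous tangent plane field \cite{Ca}. We use the following facts.
\begin{itemize}
\item In a tight contact manifold, transverse unknots have self-linking number at most $-1$, Legendrian unknots have $tb\le -1$, and the Euler class vanishes on embedded spheres \cite{Be,El}.
\item A closed manifold with a foliation without Reeb components or spherical leaves is irreducible and has infinite fundamental group \cite{No,So,Pe}. By Reeb stability, a compact connected manifold with a foliation transverse to its boundary and a disc or sphere leaf is $S^1\times D^2$ or $S^1\times S^2$.
\item If $V$ is irreducible, and $b_1(V)>0$ or $V$ contains an incompressible torus, then $V$ carries a foliation without Reeb components \cite[Theorem~5.5]{Ga1}. (In the second case, foliate the complement of the torus and spin the leaves around it.)
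\end{itemize}

Consider a continuous plane field, or a foliation, transverse to the boundary of a compact manifold. A \emph{dead end} is a compact region whose frontier is a non-empty, properly embedded integral surface, cooriented inwards. A component of such a frontier is a \emph{barrier}.

\begin{lemma}\label{l:dead}
\textup{(1)} If $\lambda_n\to\lambda$ uniformly and $D_n$ is a dead end of $\lambda_n$, then the frontiers of a subsequence converge in the $C^1$ topology to the frontier of a dead end of $\lambda$.

\textup{(2)} On a closed manifold, the union $K$ of the barriers of $\lambda$ is the set of points lying on no closed transversal. It is compact.
\end{lemma}

\begin{proof}
(1) Let $v$ be a vector field positively transverse to $\lambda$ and tangent to the boundary. For large $n$, an orbit of $v$ cannot leave $D_n$, so it crosses the frontier at most once. In each flow box the frontier is therefore at most one graph, and Ascoli's theorem applies.

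(2) A closed transversal cannot enter a dead end. Conversely, suppose that $x$ lies on no closed transversal. The endpoints of the positive transversals starting at $x$ form an open set, with $x$ in its frontier. For any frontier point $y$, this set contains the ends of the positive transversals starting at $y$ and misses the origins of those ending at $y$. So the frontier is locally a graph tangent to $\lambda$. Finally, lying on a closed transversal is an open condition.
\end{proof}

\subsection{Pairs}

Let $(\xi_+,\xi_-)$ be a positive pair on $V$ and $v$ a positively transverse vector field. Write $\xi_\pm=\ker\alpha_\pm$ with $\alpha_\pm(v)=1$. Define $X$ by $i_X\mathrm{vol}=\alpha_+\wedge\alpha_-$, and let $\phi_t$ be its flow. The field $X$ lies in $\xi_+\cap\xi_-$ and vanishes on $\Delta=\{\xi_+=\xi_-\}$. Points outside $\Delta$ are \emph{regular}. At a zero, $DX$ has positive trace and its image lies in $\xi_\pm$.

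Contracting $\alpha_\pm\wedge d\alpha_\pm=\pm b_\pm\mathrm{vol}$ with $X$ gives
\[
\mathcal L_X\alpha_\pm=a_\pm\alpha_\pm-b_\pm\alpha_\mp,\qquad b_\pm>0 .
\]
For $t>0$ the forms $\phi_{-t}^*\alpha_\pm$ are thus obtained from $\alpha_\pm$ by a matrix with positive entries and positive determinant. These matrices contract the projectivized positive quadrant at a uniform exponential rate $\kappa>0$. As in \cite{CF,Ma}, the structures $\xi_\pm^t=(\phi_t)_*\xi_\pm$ therefore converge uniformly, as $t\to+\infty$, to an invariant continuous plane field
\[
\lambda=\ker\alpha,\qquad \alpha=(1-\sigma)\alpha_++\sigma\alpha_-,\qquad \sigma\in C^0(V,(0,1)).
\]
It lies between $\xi_+^t$ and $\xi_-^t$, so it depends continuously on the pair for the $C^1$ topology.

The flow multiplies $\alpha$ at the rate $\nu=\alpha([v,X])$, which vanishes on $\Delta$. A closed orbit of period $P$ has two positive multipliers. One is $\exp\oint\nu$. The other, in the direction of $\lambda$, is at least $e^{\kappa P}$ times larger. We call the orbit a \emph{sink} if both are less than $1$. Then $\oint\nu<-\kappa P$.

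The next statement combines the branching foliation of \cite{Ma} with the approximation theorem of Burago and Ivanov \cite[Theorem~7.2]{BI}.

\begin{theorem}[Massoni, Burago--Ivanov]\label{t:massoni}
Suppose that $\xi_+$ or $\xi_-$ is tight. Then every point lies on a complete immersed integral surface of $\lambda$. For every $\epsilon>0$ there are a $C^0$ foliation $\F$ with $T\F$ $\epsilon$-close to $\lambda$, and a continuous map $h:V\to V$, $\epsilon$-close to the identity, which immerses each leaf of $\F$ as an integral surface of $\lambda$.
\end{theorem}

From now on both structures are tight. All our deformations go through positive pairs, so they preserve tightness by Gray's theorem.

\begin{lemma}\label{l:tight}
No knot transverse to $\lambda$ bounds an embedded disc. No closed orbit of $X$ bounds an embedded disc inducing the same framing as $\lambda$. Every barrier is a torus.
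\end{lemma}

\begin{proof}
A knot transverse to $\lambda$ is transverse to $\xi_+^t$ and $\xi_-^t$ for large $t$, with opposite self-linking numbers \cite{CF}. A closed orbit as in the statement would be a Legendrian unknot with $tb=0$. The Euler class of $\lambda$, which is that of $\xi_+$, evaluates on a barrier as its Euler characteristic. So no barrier is a sphere, and the characteristics of the components of a frontier add up to zero.
\end{proof}

\subsection{Reduced pairs}

A zero of $X$ is a \emph{source} if $DX$ has two eigenvalues with positive real part there. A \emph{flat chart} at a zero is a system of $C^2$ coordinates $(x,y,z)$ centred at it, with the following properties.
\begin{itemize}
\item $X$ is a positive multiple of $x\partial_x+f(y,z)\partial_y$, where $|df|\le\frac12$. At each zero of $f$, either $df=0$ or $\partial_yf>0$.
\item The surface $\{x=0\}$ is transverse to $\xi_+$ and $\xi_-$. Both trace on it the foliation $dz=0$, cooriented by $z$.
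\item On each open half of the $y$-axis, either $f$ has no zero, or $f$ vanishes near every point. In the second case we call this half \emph{still}.
\end{itemize}
A zero is \emph{repelling} if it is a source, or if it has a flat chart in which arbitrarily small boxes around it are invariant under the backward flow. It is a \emph{gate} if it has a flat chart in which $f\ge0$, with $f>0$ on the negative half-axis. This half-axis is then part of the only regular orbit converging to the gate, its \emph{separatrix}. A \emph{cycle} is a closed chain of regular orbits, each running from a gate to the next.

The pair is \emph{reduced} if
\begin{enumerate}
\item[(a)] every zero of $X$ is repelling or is a gate;
\item[(b)] every closed orbit is hyperbolic, and there is no cycle;
\item[(c)] every barrier of $\lambda$ contains a sink.
\end{enumerate}

\begin{proposition}\label{p:reduce}
Every positive pair of tight contact structures can be deformed into a reduced pair.
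\end{proposition}

We treat (c), (a) and (b) in this order.

\begin{lemma}\label{l:sinks}
After a $C^1$-small perturbation, there is a finite set of sinks such that every barrier contains one of them.
\end{lemma}

\begin{proof}
We first find $r>0$ and a $C^1$-neighbourhood $\mathcal U$ of the pair with the following property: for any pair in $\mathcal U$, a sink contained in the $r$-neighbourhood of a barrier $T$ lies in $T$. An orbit of $v$ meets $T$ at most once. So the flow time $s$ from $T$ is a $C^1$ function on a neighbourhood of uniform size. If $\psi$ is the flow of $v$ and $p\in T$, then $(X\cdot s)(\psi_sp)=\alpha_p(\psi_s^*X)$. Differentiating in $s$ gives $|X\cdot s-\nu s|\le\kappa|s|/2$ on the $r$-neighbourhood, for suitable $r$ and $\mathcal U$. If $s$ did not vanish on the sink, integrating $(X\cdot s)/s$ would give $\oint\nu\ge-\kappa P/2$, which is false. Since $T$ is invariant, it contains the sink.

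Next we show that an arbitrarily $C^1$-small perturbation creates a sink arbitrarily close to a given barrier $T$. Take coordinates $T^2\times(-1,1)$ with $v=\partial_z$, in which $T$ is the graph of a $C^1$ function $g$. Write $\alpha_\pm=dz+\beta_\pm(\cdot,z)$ and $\beta=(\beta_+-\beta_-)(\cdot,g)$. Regard $\sigma|_T$ as a function on $T^2$. Tangency to $\lambda$ reads $dg+\beta_+(\cdot,g)=\sigma\beta$. Let $g_n=g*\rho_n$ and $\sigma_n=\sigma*\rho_n$ be mollifications at scale $1/n$, and put $\beta_n=(\beta_+-\beta_-)(\cdot,g_n)$. The smooth form $\theta_n=\sigma_n\beta_n-dg_n-\beta_+(\cdot,g_n)$ equals
\[
\sigma_n(\beta_n-\beta)+\bigl[\sigma_n\beta-(\sigma\beta)*\rho_n\bigr]+\bigl[\beta_+(\cdot,g)*\rho_n-\beta_+(\cdot,g_n)\bigr].
\]
Each term tends to $0$ in $C^1$. For the first, use $|\beta_n-\beta|=O(1/n)$ and $|d\sigma_n|=o(n)$. For the second, use Friedrichs' commutator lemma. The third is clear.

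Add $\theta_n$, cut off in $z$, to both $\alpha_+$ and $\alpha_-$. Their restrictions to the graph $T_n$ of $g_n$ become $\sigma_n\beta_n$ and $(\sigma_n-1)\beta_n$. A further small perturbation replaces $\beta_n$ in both expressions by a form whose dual vector field is Morse--Smale \cite{PM}. Now $X$ is tangent to $T_n$, is Morse--Smale on it, and has positive divergence at its zeros. So it has a closed orbit that is attracting within $T_n$. The tangent planes of $T_n$ are invariant and lie between $\xi_+$ and $\xi_-$. The multiplier along $T_n$ is thus the larger one, and the orbit is a sink.

By Lemma~\ref{l:dead} we can shrink $\mathcal U$ and find $T_1,\dots,T_m$ such that every barrier of a pair in $\mathcal U$ is within Hausdorff distance $r/4$ of some $T_i$. If the current pair has a barrier this close to $T_i$, create a sink in the $r/2$-neighbourhood of $T_i$. It survives later small perturbations, and it belongs to all barriers within $r/4$ of $T_i$. Each index needs to be treated at most once.
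\end{proof}

\begin{lemma}\label{l:flat}
Suppose that $X$, as a section of $\xi_-$, is transverse to the zero section. Then \textup{(a)} can be achieved by a $C^0$-small deformation supported near $\Delta$. The gates then lie on a smooth curve, and for all but finitely many of them the positive half-axis is still.
\end{lemma}

\begin{proof}
Here $\Delta$ is a link. Let $\Delta_0\subset\Delta$ be the compact set of zeros that are not sources. On $\Delta_0$, the eigenvalues of $DX|_{\xi_-}$ are real numbers $a>0\ge e$ with $a+e>0$. Near $\Delta_0$, the invariant plane complementary to the $a$-eigenline contains $T\Delta$ and is transverse to $\xi_-$. Let $C$ be a thin band along a neighbourhood of $\Delta_0$ in $\Delta$, tangent to these planes.

Write $C=\{x=0\}$, where $x$ is defined up to sign. Choose a frame $(W,Z)$ of $\xi_-$ with $dx(W)=1$, $dx(Z)=0$ and $X=\alpha_+(Z)W-\alpha_+(W)Z$. The function $\alpha_+(Z)|_C$ vanishes to second order along $\Delta$. After a $C^1$-small perturbation of $\alpha_+$ that does not change $\Delta$, and after shrinking $C$, it vanishes identically. Then
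\[
X=xg\,W+f\,Z,\qquad\text{with } g=a \text{ and } Z\cdot f=e \text{ along }\Delta .
\]
Shrinking $C$ again, we have $g\ge c$, $g+Z\cdot f\ge c$ and $Z\cdot f\le\eta$ on $C$. Here $c>0$ is fixed and $\eta>0$ is as small as we wish.

Fix a nondecreasing function $\omega$ that vanishes exactly on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Let $k\ge0$ be a function on $C$ that is small near $\Delta_0$ and larger than $2$ near the ends of the band. For small $\epsilon$, put
\[
w=\omega(k+f^2/\epsilon^2),\qquad u=(1-w)f,\qquad C_0=\{w=0\}.
\]
Perturbing $k$, we arrange that $\partial C_0$ is smooth and has finitely many tangencies with $Z$. The function $u$ has compact support in the interior of $C$, with $u=O(\epsilon)$ and $du=O(1)$. Moreover $Z\cdot(wf)\le A\eta+O(\epsilon)$, where $A$ depends only on $\omega$.

Extend $u$ along the normal fibres of $C$. Replace $\alpha_+$ by $\alpha_++dH$, where $H=x\chi(x/\epsilon)u$ and $\chi$ is an even cut-off function. This does not depend on the sign of $x$. Since $dH=O(\epsilon)$ and $d\alpha_+$ is unchanged, this is a $C^0$-small deformation through contact forms. It replaces $g$ by $g+\chi\, Z\cdot u$. Up to $O(\epsilon)$, this is a convex combination of $g$ and $g+Z\cdot f-Z\cdot(wf)$, so it is positive. On $C$, the deformation replaces $f$ by $wf$.

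The new zeros are therefore the points of $C_0$ and those of $\Delta\setminus C_0$, and the latter are sources. Let $p\in C_0$, so that $d(wf)(p)=0$. Rescale $X$ near $p$ so that $X\cdot x=x$. Choose coordinates $(y,z)$ on $C$ with $\partial_y$ parallel to $Z$. Extend them to be constant along the strong unstable curves of $C$, which form a $C^2$ foliation near $p$ \cite{Fe}. This gives a flat chart.

If $p\in\Int C_0$, it is repelling. If $p\in\partial C_0$ and $f(p)=0$, then $Z\cdot f>0$ at $p$, and $p$ is again repelling. Otherwise we may orient $y$ so that $wf\ge0$. Then $p$ is repelling if the negative half-axis is still, and is a gate if it is not. A gate at which neither half-axis is still is a tangency point of $\partial C_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:reduce}]
Apply Lemma~\ref{l:sinks}, and choose small trapping tubes around the sinks it provides. By Lemma~\ref{l:dead}, every barrier of a plane field close to $\lambda$ meets one of the tubes. Replace the pair by $(\xi^t_+,\xi^t_-)$ with $t$ large. Any $C^0$-small deformation now moves $\lambda$ only slightly. So (c) holds after any such deformation that is $C^\infty$-small on the tubes. Make $X$ transverse to the zero section and apply Lemma~\ref{l:flat}.

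The local models show that closed orbits, and orbits issuing from gates, all leave a fixed neighbourhood of $\Delta$. We perturb $X$ outside this neighbourhood. Any small perturbation $X'$ of this kind comes from a perturbation of the pair: replace $\alpha_\pm$ by $\alpha_\pm-\alpha_\pm(X')\theta$, where $\theta(X')=1$. The Kupka--Smale argument \cite{PM} makes closed orbits generically hyperbolic.

Consider now a cycle with distinct gates. A gate whose positive half-axis is still depends on at most one parameter and emits two orbits. Requiring one of them to be the next separatrix imposes two conditions. Each of the finitely many other gates emits a one-parameter family of orbits, which gives one condition and no parameter. The orbits of the cycle can be displaced independently, and there are more conditions than parameters. By parametric transversality, generically there is no cycle.
\end{proof}

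We record the local behaviour of $\lambda$ for a reduced pair. In the flat chart of a gate, take a box with entrance face $\{y=-r\}$ transverse to $X$. Put $\tau(y,z)=\int_{-r}^y dy'/f(y',z)\in(0,\infty]$.

\begin{lemma}\label{l:local}
\textup{(1)} At a point whose backward orbit stays in a flat chart, $\lambda=\ker dz$. Near a repelling zero, $\lambda$ is the kernel of the differential of a $C^1$ function.

\textup{(2)} At a gate, the map $\pi(x,y,z)=(xe^{-\tau(y,z)},z)$ to the entrance face is $C^1$. It is the projection along backward orbits where $\tau<\infty$. Where $\tau=\infty$, we have $D\pi=(0,dz)$.

\textup{(3)} Let $S$ be an integral surface. The gates form a closed discrete subset of $S$, and $S$ contains their separatrices near them. For each zero $p\in S$ there is a compact set $E_p\subset S$ of regular non-periodic points with the following property: given a neighbourhood of $E_p$, a dense set of points near $p$ have forward orbits that meet it. If $p$ is a gate, the backward orbits of the points of $E_p$ converge to $p$.
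\end{lemma}

\begin{proof}
(1) Along a backward orbit converging to a zero, $\nu$ tends to $0$. So every vector that is contracted exponentially lies in $\lambda$. Near a source, $\lambda$ is thus tangent to the smooth strong unstable foliation of $\Delta$. In a flat chart we get $\partial_x\in\lambda$. We also get $\partial_y\in\lambda$: if $f\ne0$, because $X\in\lambda$; if $f=0<\partial_yf$, by contraction. If $f=0$ and $df=0$, the flow preserves $\partial_y$ and $\partial_z$ along the orbit. The equation of $\lambda$ is then constant along the orbit, and it is $dz=0$ at the limit point.

(2) Since $|df|\le\frac12$, Gronwall's lemma gives $|d\tau|=O(e^{\tau/2})$. So $e^{-\tau}$ is $C^1$, with zero differential where it vanishes.

(3) For a source, take for $E_p$ a small circle around $p$ in $S$. In a flat chart, $S$ meets $\{x=0\}$ along the $y$-axis, which proves the first assertion. Points with $x\neq0$ leave a small box in forward time. Let $E_p$ be the set of limits of their exit points as the starting point tends to $p$. It lies in $\{z=0\}$, and the backward orbits of its points stay in the box. The coordinate $y$ cannot advance along a still half-axis, so $E_p$ contains no zero. For a gate, the points of $E_p$ have $y\ge0$, with $y=0$ if the positive half-axis is still. They therefore converge to $p$ in backward time.

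It remains to see that $E_p\subset S$. For a repelling zero this follows from (1). For a gate, note that $|z|\le A|x|$ on $S$ for some constant $A$. Suppose that $(x_0,y_0,z_0)\in S$ has $y_0\ge0$ and $z_0\ne0$. Its backward orbit stays in $S$, so it reaches the entrance face at a time $\tau$ with $|z_0|\le A|x_0|e^{-\tau}$. On the way it crosses $\{y=0\}$, whence $r\le|z_0|e^{\tau/2}\le A|x_0|$. So $S$ contains $\{z=0,\ y\ge0\}$ near $p$, and it suffices to choose the box small.
\end{proof}

\section{Unique integrability}

In this section the pair is reduced. Let $\Omega$ be the set of points having a neighbourhood foliated by $C^1$ integral surfaces, in such a way that every path tangent to $\lambda$ stays in a leaf. It is open and invariant. A regular point belongs to $\Omega$ if and only if the trace of $\lambda$ on a disc transverse to $X$ has unique integral curves near that point. By Lemma~\ref{l:local}, $\Omega$ contains the repelling zeros. It contains a gate as soon as it contains its separatrix, since we can pull back the foliation by $\pi$.

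\begin{theorem}\label{t:unique}
Let $\Gamma$ be a finite union of sinks and $\B$ its basin of attraction. Let $c$ be an integral arc of $\lambda$ in a disc transverse to $X$, starting at a point $x$ and contained in $\overline\B\setminus\Gamma$. Then every integral arc of the disc that leaves $x$ in the same direction coincides with $c$ near $x$.

Consequently $\Int\overline\B\setminus\Gamma\subset\Omega$. Moreover, $\Omega$ contains every repelling closed orbit.
\end{theorem}

\begin{proof}
On a small disc transverse to $X$ we use coordinates $(u_+,u_-)$ such that $du_\pm$ is a positive multiple of $\alpha_\pm$. We order points and vectors componentwise. Integral arcs have negative slopes, bounded away from $0$ and $-\infty$.

Cover $V$ by finitely many open sets of three kinds: flow boxes, boxes around gates, and backward invariant neighbourhoods of repelling zeros. A set of the first two kinds projects to its entrance face, along backward orbits or by $\pi$. Call a \emph{step} the restriction, to part of one of these faces or of the given disc, of $\phi_{-1}$ followed by such a projection. By Section~2.2 and Lemma~\ref{l:local}, a step $G$ is $C^1$ and has the following properties.
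\begin{itemize}
\item $DG$ has positive entries and nonnegative determinant, and maps $\lambda$ into $\lambda$.
\item Where $DG$ is invertible, $G$ moves points backwards along their orbits for a time at least $1$. Elsewhere the kernel of $DG$ is the trace of $\lambda$.
\end{itemize}
(For $\pi$, note that $\alpha$ is a positive combination of $\alpha_+$ and $\alpha_-$, and that both are positive on the direction of $\partial_z$ along $\{x=0\}$.) Thus $G$ is increasing. It maps integral arcs monotonically onto integral arcs or points. By compactness, the entries of $DG$ lie in a fixed compact subset of $(0,\infty)$. Also, for small $\delta$, each $\delta$-ball is either in the domain of a step, on which $DG$ is nearly constant, or is sent by $\phi_{-1}$ into a set of the third kind.

Define $x_0=x$ and $x_{k+1}=G_k(x_k)$, where $G_k$ is a step defined on the $\delta$-ball around $x_k$. Write $G^k=G_{k-1}\circ\dots\circ G_0$. If the process stops at $x_k$, the trace of $\lambda$ has a $C^1$ first integral near $x_k$. Its composition with $G^k$ is a first integral near $x$ without critical points, and we are done. So assume that the process does not stop.

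Suppose that an arc $c'$ does not coincide with $c$ near $x$. Then there are distinct points $q\in c$ and $q'\in c'$, arbitrarily close to $x$, with $q'-q$ parallel to $(1,1)$. Write $q_k=G^k(q)$ and $q_k'=G^k(q')$.

\smallskip
\emph{The points $q_k$ and $q_k'$ cannot both stay within $\delta$ of $x_k$ for all $k$.} Suppose they do, and let $w_k=\pm(q_k'-q_k)$, with the sign that makes it positive. The two components of $w_k$ have bounded ratio. Let $h_k=q_k-x_k$, and let $m_k$ be the least number with $-m_kw_k\le h_k\le m_kw_k$. The components of $h_k$ have opposite signs or vanish. So the nonnegative vectors $m_kw_k\pm h_k$ have norm comparable to $m_k|w_k|$. Both components of their images under $DG_k(x_k)$ are then comparable to $m_k|w_k|$. For small $\delta$ the nonlinear errors are negligible in comparison. Hence
\[
m_kw_{k+1}\pm h_{k+1}\ \ge\ \epsilon_0\, m_kw_{k+1}
\]
for a uniform $\epsilon_0>0$, and $m_k\to0$. The same holds for the numbers $m_k'$ attached to $q_k'-x_k$. But the difference of these two vectors is $\pm w_k$, so $m_k+m'_k\ge1$. This is a contradiction.

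\smallskip
Let $n$ be the first index at which one of the two points is farther than $\delta$ from $x_n$. The points $q_n$ and $q_n'$ are ordered, and both lie on integral arcs leaving $x_n$ in the same direction. So their distances to $x_n$ are comparable. Let $R_k$ be the coordinate rectangle with opposite corners $x_k$ and $q_k$. Both sides of $R_n$ are comparable to $\delta$.

\emph{For $k<n$ we have $G_k(R_k)\supset R_{k+1}$.} Say that $x_k$ is the upper left corner of $R_k$, so that $x_{k+1}$ is the upper left corner of $R_{k+1}$. Points of the left side of $R_k$ are $\le x_k$, so their images have first coordinate at most that of $x_{k+1}$. The other three sides satisfy the analogous inequalities. The Poincar\'e--Miranda theorem gives the inclusion.

\smallskip
Now let $q$ tend to $x$ along a sequence $q^j$. The indices $n_j$ tend to infinity. After extraction, the rectangles $R^j_{n_j}$ lie in one disc and converge to a nondegenerate rectangle $R$. The images of the arcs $[x,q^j]\subset c$ converge to an integral arc crossing the interior of $R$.

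At a point of $c$ where $DG^{n_j}$ is singular, it kills the tangent to $c$. By Sard's theorem, a dense subset of each image arc therefore lies on backward orbits of $c$. So the limit arc lies in $\overline\B$, and $\B\cap\Int R$ is a non-empty open set. By Sard's theorem again, it contains a point $p$ that is a critical value of none of the maps $G^{n_j}$. For large $j$ we have $p=G^{n_j}(p_j)$ with $p_j\in R_0^j$. Hence $p_j=\phi_{t_j}(p)$ with $t_j\ge n_j$. Since $p_j\to x$ and $p\in\B$, we get $x\in\Gamma$, a contradiction.

The inclusion $\Int\overline\B\setminus\Gamma\subset\Omega$ follows at regular points, and then at zeros by the remarks preceding the theorem. Near a repelling closed orbit, take for every $G_k$ the backward return map. All images then stay small, and the argument with the numbers $m_k$ gives uniqueness.
\end{proof}

\begin{proposition}\label{p:barrier}
There are a finite union $\Gamma\subset K$ of sinks, with basin $\B$, and a compact backward invariant neighbourhood $B^*\subset\Omega$ of finitely many repelling closed orbits, such that $K\subset\Int\overline\B\cup\Int B^*$. In particular $K\setminus\Gamma\subset\Omega$.
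\end{proposition}

\begin{proof}
Let $U$ be the union of the sets $\Int\overline\B$ over all finite unions of sinks contained in $K$. It is open and invariant. Since $K$ is compact, it suffices to show that a point of a barrier $T$ lies in $U$ or on a repelling closed orbit.

If $p\in T$ is a zero and $E_p\subset U$, then $p\in U$, by Lemma~\ref{l:local} and the compactness of $E_p$. The same holds for a closed orbit of saddle type in $T$. In that case $E_p$ is replaced by a fundamental domain of its unstable manifold, which lies in $T$. So if the assertion fails, $T\setminus U$ contains a regular non-periodic point $q$.

The torus $T$ contains a sink, which is essential in $T$ by Lemma~\ref{l:tight}. The $\omega$-limit set of $q$ lies in the complementary annulus and outside $U$. It contains no repelling zero, and $T$ contains finitely many gates. So the Poincar\'e--Bendixson theorem applies. The limit set is not a closed orbit, since this would be a sink by hyperbolicity. It contains no cycle. Hence it is a gate $p_1\notin U$.

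Some point of $E_{p_1}$ then lies outside $U$. Its orbit runs from $p_1$ to a gate $p_2\in T\setminus U$. Continuing in this way we obtain a cycle, contrary to (b).
\end{proof}

\section{Positive pairs of tight contact structures}

\begin{theorem}\label{t:main}
A closed connected oriented three-manifold $V$ carries a positive pair of tight contact structures if and only if it carries a cooriented foliation without Reeb components. In that case either $V=S^1\times S^2$, or $V$ is irreducible and its universal cover is $\R^3$.
\end{theorem}

\begin{remark}\label{r:sphere}
The exception occurs. In polar coordinates $(r,\theta)$ on $S^2$, the forms
\[
\cos r\,dt+\sin r\,dr\pm\sin^2r\,d\theta
\]
define a positive pair on $S^1\times S^2$. Removing the term in $dr$ is a deformation through contact forms, and leads to the standard tight structures.
\end{remark}

The ``if'' part is known: on any other manifold, a foliation without Reeb components is approximated by positive and negative tight contact structures \cite{Co2,Bo}. The last sentence of the theorem follows from Section~2.1 and \cite{Pe}. We prove the ``only if'' part.

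We may assume that the pair is reduced. Take $\Gamma$, $\B$ and $B^*$ from Proposition~\ref{p:barrier}. For each sink $\gamma\subset\Gamma$, choose a small tube $B_\gamma\subset\B$ with $X$ pointing inwards along its boundary.

\begin{lemma}\label{l:N}
The set $K$ has a compact neighbourhood $N\subset\Int\overline\B\cup\Int B^*$, containing the tubes, with the following properties.

\textup{(1)} $N$ is a circle bundle over a surface. The sinks of $\Gamma$ are fibres, and the fibration and $\lambda$ give them the same framing.

\textup{(2)} $\partial N$ lies in $\Omega$ and is transverse to $\lambda$. Each of its components consists alternately of annuli contained in the tori $\partial B_\gamma$ and of annuli swept out by fibres transverse to $\lambda$.

\textup{(3)} $N$ deformation retracts onto a subset $K'$ of $K$.
\end{lemma}

\begin{proof}
Every sink contained in $K$ belongs to $\Gamma$. A barrier that meets $B_\gamma$ contains $\gamma$ and meets $B_\gamma$ in an annulus around it. By (c) and Lemma~\ref{l:tight}, the part of $K$ outside the open tubes is therefore a compact union of annuli. These are leaves of the foliation defined by $\lambda$ on $\Omega$ outside the tubes. Near such an annulus $A$, this foliation is the product of $[0,1]$ with a foliation of a transverse annulus $S^1\times I$.

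An annular leaf $A'$ close to $A$ also lies in $K$. Indeed, extend $A$ and $A'$ to the sinks by forward orbits. Together they bound a region, so a closed transversal through $A'$ would meet $K$. It follows that there are leaves of $S^1\times I$ that are not closed, arbitrarily near each component of the trace of $K$ and on both sides of it.

The spiralling region of such a leaf contains smooth closed transversals. Any two of them are isotopic through closed transversals: the annulus between them is crossed by all leaves, hence by those of any nearby smooth line field. So they can be chosen to depend smoothly on the coordinate in $[0,1]$.

By compactness, we can thus cover $K$ outside the tubes by finitely many disjoint boxes $S^1\times I\times[0,1]$. Each box has its ends on the tubes, has its two sides swept out by closed transversals, and contains an annulus of $K$. Let $N$ be the union of the tubes and boxes, with rounded corners. For $K'$, take $\Gamma$ together with one annulus of $K$ from each box, extended to the sinks.
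\end{proof}

Put $Y=V\setminus\Int N$. From now on $v$ is a vector field positively transverse to $\lambda$ and tangent to $\partial N$. By (1) and Lemma~\ref{l:tight}, \emph{if a component of $\partial N$ bounds a solid torus, its meridian is not a fibre}. By (2), a Reeb annulus of the foliation traced by $\lambda$ on $\partial N$ is parallel to the fibres.

\begin{lemma}\label{l:solid}
Let $T$ be a component of $\partial N$ that bounds a solid torus on the side of $N$. Suppose that the foliation traced by $\lambda$ on $T$ has no Reeb annulus. Then all its leaves are meridians, and every path in $Y$ that is tangent to $\lambda$ and starts on $T$ stays in $\Omega$.
\end{lemma}

\begin{proof}
By Kneser's theorem \cite{HH}, the foliation of $T$ is a suspension. If some leaf were not a meridian, there would be a simple closed transversal isotopic to the meridian, contrary to Lemma~\ref{l:tight}. Each leaf crosses an annulus of some $\partial B_\gamma$, since it is not parallel to the fibres.

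Suppose that a tangent path leaves $\Omega$. By Theorem~\ref{t:massoni}, there is a small integral disc $P\subset\Int Y$ through a point of the path just before its first exit, and $P$ contains the exit point. The zeros in $P\setminus\Omega$ are gates. They are discrete in $P$, and their separatrices lie outside $\Omega$. So, moving in $P$, we can arrange to leave $\Omega$ for the first time at a regular point. Since $\Omega$ is invariant, we can do so transversally to $X$.

We obtain a meridian leaf $c\subset T$ and an embedded tangent arc $\rho_1\subset Y$ from $c$ to a regular point $x\notin\Omega$. The arc lies in $\Omega$ except at $x$, and is transverse to $X$ at $x$. Let $\rho_0$ be a short orbit segment from $c$ into $\Int B_\gamma$. The flow of $v$ gives a product neighbourhood $\Sigma\times[-1,1]$ of $c\cup\rho_0\cup\rho_1$, where $\Sigma$ is an annulus. Plane fields close to $\lambda$ are connections on it. We give the same names to the projections of the three curves, which we may take smooth, and we extend $\rho_1$ slightly past $x$. The two arcs lie on opposite sides of $c$.

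The open set
\[
O=\bigl(V\setminus(\overline\B\cup B^*)\bigr)\cup\bigcup_\gamma\Int B_\gamma
\]
is forward invariant and disjoint from $T$. Let $\chi_n\ge0$ be smooth functions, equal to $1$ outside $O$, that vanish on an increasing sequence of compact sets exhausting $O$. Let $\zeta_{k,n}$ be the image of $\xi_+^k$ under the time-$n$ flow of $\chi_nX$. This tight structure lies between $\xi_+^k$ and $\lambda$. It equals $\xi_+^{k+n}$ outside $O$. On any compact subset of $O$ it equals $\xi_+^k$ for large $n$.

\smallskip
\emph{Claim. For $i=0$ and for $i=1$, there are an initial segment $\rho$ of $\rho_i$, an interval $[b,b']$ in the fibre over its origin, and a compact segment $J\subset O$ in the fibre over its end, with the following property. For some $k$ and infinitely many $n$, the $\zeta_{k,n}$-transport along $\rho$ sends $[b,b']$ into $J$.}

For $i=0$ this is clear, since $\rho_0\subset\Omega$. For $i=1$, let $I$ be a small interval around the initial point of the tangent arc, in its fibre. The tangent arc is the only $\lambda$-lift up to $x$. So all $\lambda$-lifts of $\rho_1$ starting in $I$ stay in the product neighbourhood, provided $I$ and the extension are short.

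For rational $b\in I$, take the $\zeta_{k,n}$-lift starting at $b$. Let $n$ and then $k$ tend to infinity along diagonal subsequences. The limits $c_b$ are $\lambda$-lifts, and they are nondecreasing in $b$. For $a\in \Int I$ put $c_{a+}=\inf_{b>a}c_b$. If some $c_{a+}$ meets $O$, then $c_b$ and $c_{b'}$ cross the interior of a common segment $J\subset O$ for $b<b'$ slightly above $a$. This proves the claim in that case.

Otherwise, each $c_{a+}$ lies in $\Omega$ away from $x$, and in $\overline\B\setminus\Gamma$ near $x$. By Theorem~\ref{t:unique}, it meets no other $\lambda$-lift. These curves are then pairwise disjoint and depend continuously on $a$. They fill a neighbourhood of $x$ in the strip over $\rho_1$, which is transverse to $X$ at $x$. So $x\in\Int\overline\B\setminus\Gamma\subset\Omega$, which is false. The claim is proved.

\smallskip
Fix $i$, and attach a small disc in $\Sigma$ to the end of $\rho$. Consider the loop that runs along $\rho$, around the disc, back along $\rho$, and then around $c$. Orient the boundary of the disc so that this loop is a limit of simple curves isotopic to $c$. The required orientations are opposite for $i=0$ and $i=1$. By the contact condition, the holonomy of $\xi_+^k$ around the disc moves every point of $J$ by at least some $\eta>0$. It moves points up for one value of $i$ and down for the other.

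Suppose that it moves them up. Divide $[b,b']$ into more than $|J|/\eta$ equal parts. For each $n$ as in the claim, one part $[q,q']$ has an image $[\bar q,\bar q']\subset J$ of length less than $\eta$. For large $n$, the structure $\zeta_{k,n}$ equals $\xi_+^k$ near $J$. So the boundary of the disc has a negatively transverse lift from $\bar q$ to $\bar q'$. The holonomy of $\zeta_{k,n}$ around $c$ tends to the identity as $n\to\infty$. So for large $n$, the curve $c$ has a negatively transverse lift from $q'$ to $q$.

Join these lifts by the two Legendrian lifts of $\rho$, and perturb. We get a negatively transverse knot that projects to a simple curve of $\Sigma$ isotopic to $c$. The other value of $i$ gives in the same way a positively transverse knot, for another of the structures $\zeta_{k,n}$.

Both knots are isotopic to $c$ through knots nowhere tangent to $v$. Along them, $v$ gives the framing of a spanning disc. Orient each knot by its contact structure. Its self-linking number is then, up to a universal sign, the winding number of its tangent in $TV/\R v$, relative to a trivialization over the disc. The two orientations are opposite, so the two self-linking numbers are opposite. They cannot both be at most $-1$.
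\end{proof}

\begin{lemma}\label{l:F}
There is a $C^0$ foliation of $Y$, transverse to $\partial Y$ and without dead ends, with the following properties. It is a fibration by meridians on every torus as in Lemma~\ref{l:solid}. It has a Reeb annulus parallel to the fibres on every boundary torus where $\lambda$ has one.
\end{lemma}

\begin{proof}
Take $\F$ and $h$ from Theorem~\ref{t:massoni}, with $\epsilon$ small. In a collar of $\partial N$, the plane field $\lambda$ defines a product foliation. Let $c\subset\partial N$ be a closed leaf, and let $P$ be the corresponding annulus in the collar. The set $h^{-1}(P)\cap\partial N$ is non-empty, compact, saturated by $\F|_{\partial N}$, and close to $c$. It therefore contains a closed leaf, oriented like $c$. A Reeb annulus exists exactly when there are two oppositely oriented closed leaves, so Reeb annuli persist.

Now let $T$ be as in Lemma~\ref{l:solid}. The foliation $\F|_T$ consists of closed meridians and of thin spiralling annuli. The map $h$ sends the closure of each such annulus into a single leaf of the collar. Let $\mathcal L$ be the union of the leaves of $\lambda$ in $Y$ that meet one of these tori, extended into the collar. By Lemma~\ref{l:solid}, they are complete and lie in $\Omega$. Hence, in flow boxes of a fixed size, an integral surface that meets a plaque of $\mathcal L$ coincides with it.

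Call a short segment of an orbit of $v$ in $Y$ \emph{collapsed} if $h$ maps it into one plaque of $\mathcal L$. Such a segment has length $O(\epsilon)$. The holonomy of $\F|_Y$ transports collapsed segments to collapsed segments, by the uniqueness just stated. The length bound ensures that this transport can be continued along every leafwise path. So the maximal collapsed segments form disjoint interval bundles, each bounded by leaves of $\F|_Y$. They contain all the spiralling annuli above.

On each of these bundles, replace $\F$ by the affine interpolation, along $v$, of its two boundary leaves. The result is a $C^0$ foliation that tends to $\lambda$ as $\epsilon\to0$. It is a fibration by circles on each torus $T$. A closed leaf of $\partial Y$ either survives or lies in a bundle whose trace is bounded by closed leaves, so the Reeb annuli remain.

It remains to exclude dead ends for small $\epsilon$. If they existed for arbitrarily small $\epsilon$, Lemma~\ref{l:dead} would give a dead end of $\lambda|_Y$, with frontier $S$. The curves of $\partial S$ cannot meet a closed transversal contained in $\partial Y$. So they lie in the tori $\partial B_\gamma$. Extend $S$ to the sinks by forward orbits, obtaining a surface $S^+$. Its class in
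\[
H_2(V,K')\simeq H_2(V,N)\simeq H_2(Y,\partial Y)
\]
is $[S]=0$. But $S$ is disjoint from $K$, so some closed transversal passes through it. This transversal avoids $K$ and meets $S^+$ only positively. This is a contradiction.
\end{proof}

\begin{lemma}\label{l:fill}
Let $\F$ be a foliation of a compact oriented three-manifold $M$, transverse to $\partial M$, without disc leaves or dead ends. Let $\widehat M$ be obtained by Dehn filling some boundary tori on which $\F$ has a Reeb annulus, along slopes different from those of these annuli. Then $\widehat M$ has a foliation transverse to its boundary and without dead ends.
\end{lemma}

\begin{proof}
For an increasing homeomorphism of $[0,1]$, call \emph{gaps} the components of the complement of its fixed set. Each gap has a direction, up or down. Call the homeomorphism \emph{mixed} if the gaps have dense union, none is first or last, and gaps of both directions lie between any two. A back-and-forth argument shows that all mixed homeomorphisms are conjugate. Fix one, $\tau$, and embed it in a flow $\tau^t$ with the same fixed points. Then $\tau^t$ is mixed for $t\ne0$. Also $\tau$ is a commutator, since it is conjugate to $\tau^2$.

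Every leaf $L$ admits a representation of $\pi_1(L)$ that sends all its boundary circles to mixed homeomorphisms. If $L$ is compact with connected boundary, it has positive genus, and we use a commutator. Otherwise all its boundary circles are nonzero in $H_1(L;\mathbb Z)$. We then embed this group in $\R$ and use the flow.

A torus to be filled consists of an even number of Reeb annuli, separated by annuli or circles $A_i$ that are foliated as suspensions \cite{HH}. Choose a countable dense set of closed leaves in the $A_i$. Include their boundary leaves and those of all their spiralling regions. Blow up the leaves of $\F$ containing these curves, and insert the interval bundles given by the representations above (\cite{Ga2}, \cite[Theorem~7.3]{KR}). Each $A_i$ is now an annulus with mixed holonomy. Cut it along a gap into three annuli $A_i^-$, $A_i^0$, $A_i^+$. The outer two have mixed holonomy, and we can prescribe the direction of $A_i^0$.

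We now foliate the solid torus. Cap each Reeb annulus with half of a Reeb component. Around the cap, join the adjacent annuli $A_i^+$ and $A_{i+1}^-$ by a product foliation. This is possible because their holonomies are conjugate.

What remains is a solid torus whose boundary consists alternately of annular leaves and of the annuli $A_i^0$. Their slope is not the meridian. So this solid torus is a cyclic quotient of $P\times S^1$, where $P$ is a polygon. Choose an invariant function $u$ on $P$ that tends to $+\infty$ and $-\infty$ alternately at the tangential sides, and is monotone along the other sides. Foliate by the graphs of $u+\mathrm{const}$ modulo $1$ and by the tangential annuli. On each transverse annulus, the holonomy of this stack of saddles has a single gap. We choose the directions of the $A_i^0$ to match.

Every leaf of the solid torus meets its boundary. A dead end of the new foliation would thus intersect $M$ in a dead end. Collapsing the inserted intervals would then give a dead end of $\F$.
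\end{proof}

\begin{lemma}\label{l:Lspace}
Suppose that $V$ is $\R P^3\#\R P^3$, or is a Heegaard Floer $L$-space that is Seifert fibred over $S^2$ with at most three singular fibres. Then a positive and a negative tight contact structure on $V$ are never homotopic as plane fields.
\end{lemma}

\begin{proof}
On $V$ and on $-V$, every tight structure has nonzero Ozsv\'ath--Szab\'o invariant. With three singular fibres this is the theorem of Matkovi\v c \cite{Mt}. In the other cases the structure is Stein fillable \cite{El,Gi,Ho,Co1}. The invariant of $\xi_+$ has degree $-d_3(\xi_+)-\frac12$ in $\widehat{HF}(-V,\mathfrak s)$ \cite{OS}. Since $V$ is an $L$-space, this gives $d_3(\xi_+)=d(V,\mathfrak s)-\frac12$, where $d$ is the correction term. Both $d_3$ and $d$ change sign with the orientation, and $d$ is invariant under conjugation of $\mathfrak s$. If $\xi_-$ were homotopic to $\xi_+$, the same argument on $-V$ would give $d_3(\xi_+)=d(V,\mathfrak s)+\frac12$.
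\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{t:main}]
We enlarge $N$ as follows. Suppose that the complement of a component of $N$ has a component that is a solid torus. Add this solid torus to it, discarding the other components of $N$ that the solid torus contains. Its meridian is not a fibre, so the Seifert fibration extends. The number of boundary tori decreases, so the process ends. We obtain a Seifert fibred submanifold $N'$, and $Y'=V\setminus\Int N'$ is a union of components of $Y$. No component of $N'$ has a solid torus among its complementary components.

Suppose first that $N'\neq V$. Let $\widehat Y$ be the union of $Y'$ and of the components of $N'$ that are solid tori. Restrict the foliation of Lemma~\ref{l:F} to $Y'$. On the boundary of each of these solid tori, it is either a fibration by meridians or has a Reeb annulus that is not meridional. Fill the tori of the first kind by discs. This creates no dead end. There is no disc leaf either, since no component of the resulting manifold is a solid torus. Fill the other tori by Lemma~\ref{l:fill}. We obtain a foliation of $\widehat Y$ that is transverse to the boundary and has no dead ends.

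If $\widehat Y=V$, this foliation has no Reeb component, and we are done. Otherwise, every component of $\widehat Y$ has non-empty boundary, and none is a solid torus. The doubled foliation then has no Reeb component and no spherical leaf. So the double is irreducible, and $\widehat Y$ is irreducible with incompressible boundary. The same is true of the remaining components of $N'$, which are Seifert fibred with boundary and are not solid tori. Hence $V$ is irreducible and contains an incompressible torus. Gabai's theorem gives the foliation.

Suppose finally that $V=N'$ is Seifert fibred. If $V=S^1\times S^2$, take the foliation by spheres. The two structures are homotopic, since both are transverse to one vector field. So Lemma~\ref{l:Lspace} excludes $\R P^3\#\R P^3$, and any other such $V$ is irreducible. By Gabai's theorem we may assume that $V$ is a rational homology sphere without incompressible tori. It then fibres over $S^2$ with at most three singular fibres. It is not an $L$-space, by Lemma~\ref{l:Lspace}. By \cite[Theorem~1.1]{LS}, it carries a taut foliation.
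\end{proof}

\begin{remark}
On an atoroidal manifold, a foliation without Reeb components has no dead end. For such manifolds, carrying a taut foliation is therefore equivalent to carrying a positive pair of tight contact structures.
\end{remark}

Colin and Firmo asked whether positivity can be weakened to the condition that $\xi_+$ and $\xi_-$ be homotopic. They conjectured that this condition already forces the universal cover to be $\R^3$. For irreducible manifolds, their conjecture follows from Lemma~\ref{l:Lspace} and \cite{Pe}, because a spherical manifold is an $L$-space of the type considered there. For reducible manifolds it fails, by Remark~\ref{r:sphere}. The next example shows that a homotopic pair of tight structures cannot always be deformed into a positive pair.

\begin{example}
Let $V_0$ be the product of a circle and a surface of genus two. Take a tight pair approximating the fibration by surfaces, and form the connected sum of three copies. The resulting structures are tight \cite{Co1} and homotopic over the $2$-skeleton. Their Euler class has divisibility $2$, so the remaining obstruction to a homotopy lies in $\mathbb Z/2$. The two connected sums contribute equally to it, so it vanishes. Yet by Theorem~\ref{t:main}, the manifold $V_0\#V_0\#V_0$ carries no positive pair of tight structures.
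\end{example}

Our construction changes the plane field inside $N'$, so it gives no control on the homotopy class of the final foliation.

\medskip\noindent
\textbf{Problem.} Given a positive pair of tight contact structures on $V\ne S^1\times S^2$, is there a foliation without Reeb components in its homotopy class? Are the two structures universally tight?

\end{document}
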